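\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\EE{\mathbb{E}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\cM{\mathcal{M}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\ee{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[Brown measures of non-commutative polynomials]{Brown measures of non-commutative polynomials: analytic subordination and absolute continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nonconstant polynomial in free circular elements has an absolutely continuous Brown measure. More generally, we determine exactly which polynomials have an absolutely continuous Brown measure at every free semicircular perturbation of every selfadjoint tuple. The exceptions are the polynomials $q(Y)$, where $q$ has one variable and $JY=Y^*J$ for some nonzero polynomial $J$. For these, the singular part lies on an algebraic curve and has a density with respect to arc length. The proof rests on two uniform estimates for a matrix-valued subordination function.
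\end{abstract}

\maketitle

\section{Introduction}

A polynomial in large independent random matrices is modelled by the same polynomial in free random variables. If the polynomial is not selfadjoint, the role of the eigenvalue distribution is taken by the Brown measure \cite{Br}, a probability measure on the complex plane. Convergence of the eigenvalues to this measure was proved for quadratic polynomials in Ginibre matrices in \cite{CGH}. It has recently been obtained for polynomials of any degree, in GUE matrices \cite{CKMYZ} and, under suitable hypotheses on the entries, in non-Gaussian matrices \cite{Han}.

Much less is known about the nature of the limit. For nonconstant selfadjoint polynomials in free semicircular elements, Shlyakhtenko and Skoufranis \cite{SS} showed that the distribution has no atoms and has an algebraic Cauchy transform, so that it has a density on the line. The corresponding problem in the plane is the subject of this paper: \emph{when is the Brown measure of a polynomial absolutely continuous with respect to area?} For instance, can a polynomial in Ginibre matrices send a positive proportion of its eigenvalues to a curve?

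Answers are available for special classes. These include $R$-diagonal elements \cite{HL}, circular and elliptic perturbations of a given operator \cite{BL,Zh,BYZ}, and operator-valued circular elements with a nondegenerate covariance \cite{AK1,AK2}. Individual polynomials can also be treated; thus \cite[Proposition 7.6]{CKMYZ} proves absolute continuity for $c^2+c^*$, with $c$ circular, by a detailed analysis of a pencil of size two. We know of no result that covers all polynomials, even in circular elements without their adjoints.

We start from the idea of Belinschi, Speicher, Treilhard and Vargas \cite{BSTV}. One rewrites a scalar problem in terms of matrices which are free over the constant matrices, and then uses a subordination equation, which remains valid arbitrarily close to the real axis. As an example, $z-x_1x_2-ix_3$ has the same Fuglede--Kadison determinant as
\begin{equation}\label{example}
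\begin{pmatrix} z-ix_3&-x_1\\ -x_2&1\end{pmatrix},
\end{equation}
and this matrix is affine in the variables. The additive form of the method was developed in \cite{BMS}, and it was adapted to the computation of Brown measures in \cite{BSS}.

To pass from computation to regularity, one has to differentiate the subordination function, with bounds that survive at the real axis. The usual estimates \cite{AEK,AK1} require a lower bound on the covariance of the matrix. Linearizations such as \eqref{example} do not satisfy it. Moreover, the derivative really can blow up along a curve, as it does for selfadjoint polynomials.

Our contribution is to show that this is a purely algebraic phenomenon. If the linearization is irreducible, then the subordination function is bounded. If in addition the linearization is not equivalent to its own adjoint, then the Brown measure has a bounded density near the given point. This leads to a necessary and sufficient condition on the polynomial, Theorem \ref{main}. It applies to all tuples $y+ts$ with $s$ semicircular and free from $y$, and nothing is assumed about the joint distribution of $y$. In the exceptional case we locate the singular part, but we do not give a formula for its mass.

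Several tools are borrowed. The weighted norms in Lemma \ref{deriv} are in the spirit of the symmetrization in \cite{AEK}. That equality in a Schwarz inequality produces intertwiners is familiar from the Perron--Frobenius theory of positive maps \cite{EH}, and the use of determinants to control condition numbers is familiar from operator scaling \cite{Gu}. On the algebraic side we rely on Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vol}.

Section 2 contains the main theorem and its proof. In Section 3 we apply it to polynomials in circular elements, and to a product for which a planar and a linear part coexist.

\section{Polynomials in free random variables}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$. On $M_m(\cM)=M_m(\CC)\otimes\cM$ we use the conditional expectation $\EE=\mathrm{id}\otimes\tau$, the unnormalized trace $\varphi=\Tr\otimes\tau$, and the norm $\|T\|_2=\varphi(T^*T)^{1/2}$. The Fuglede--Kadison determinant is $\Delta(T)=\exp\varphi(\log|T|)$. It is multiplicative, it factors over the diagonal blocks of a block triangular matrix, and it equals $|\det T|$ for $T\in M_m(\CC)$. Along a smooth path of invertible elements, $(\log\Delta(T))'=\Re\varphi(T^{-1}T')$.

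The \emph{Brown measure} of $T\in\cM$ is the probability measure $\mu_T$ determined by
$$
\log\Delta(z-T)=\int\log|z-w|\,d\mu_T(w),\qquad z\in\CC.
$$
It is $(2\pi)^{-1}$ times the distributional Laplacian of the left side, and it is supported in the spectrum of $T$. For a polynomial $q$ in one variable, $\mu_{q(T)}=q_*\mu_T$. We refer to \cite{Br} for these facts.

Throughout, $y=(y_1,\dots,y_n)$ is a tuple of selfadjoint elements of $\cM$, and $s=(s_1,\dots,s_n)$ is a family of free standard semicircular elements which is free from $y$. We write $\cF=\CC\langle x_1,\dots,x_n\rangle$, with the involution $x_i^*=x_i$.

\begin{definition}
A nonconstant $P\in\cF$ is {\em composite} if $P=q(Y)$ for some $Y\in\cF$ and some one-variable polynomial $q$ of degree at least two. A polynomial $Y$ is {\em pseudo-Hermitian} if $JY=Y^*J$ for some nonzero $J=J^*\in\cF$. A nonconstant $P$ is {\em exceptional} if $P=q(Y)$, with $Y$ pseudo-Hermitian and $q$ a complex polynomial in one variable.
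\end{definition}

We shall use the following results about $\cF$. The letter $\Xi$ denotes an $n$-tuple of complex $N\times N$ matrices.
\begin{itemize}
\item[(A1)] Every right ideal of $\cF$ is a free right module (Cohn \cite{Co}).
\item[(A2)] If $Y$ is nonconstant and not composite, then for all but finitely many $z\in\CC$ the polynomial $z-Y$ is not a product of two nonconstant polynomials \cite{Vol}.
\item[(A3)] If $f(\Xi)$ and $g(\Xi)$ have the same eigenvalues for all $\Xi$ of all sizes, then $fJ=Jg$ for some nonzero $J\in\cF$ \cite{Vol}.
\item[(A4)] If $g\ne0$ and $N$ is large, then $g(\Xi)$ is invertible for generic $\Xi$. If $g$ is nonconstant and $N$ is a large prime, then $g(\Xi)$ has $N$ distinct eigenvalues for generic $\Xi$.
\end{itemize}
Statement (A4) is a standard consequence of Amitsur's theorem that two or more generic $N\times N$ matrices generate a division algebra of degree $N$ \cite{Ro}. Indeed, for large $N$ a nonzero polynomial is nonzero in that algebra, and a nonconstant one is not central. If $N$ is prime, a noncentral element has degree $N$ over the centre. Hermitian tuples are Zariski dense, so generic tuples may be taken Hermitian.

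\subsection{Analytic transforms}\label{transforms}

A \emph{pencil} is a tuple $a=(a_0,\dots,a_n)$ in $M_k(\CC)$. We call it \emph{irreducible} if $a_0$ is invertible and $a_0^{-1}a_1,\dots,a_0^{-1}a_n$ generate $M_k(\CC)$ as a unital algebra. We call it \emph{self-dual} if there are invertible matrices $U,W$ with $Ua_j=a_j^*W$ for $0\le j\le n$. Sums over $i$ will always run from $1$ to $n$. Put
$$
L=a_0\otimes1+\sum_i a_i\otimes(y_i+s_i),\qquad
H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix},\qquad
b_j=\begin{pmatrix}0&a_j\\a_j^*&0\end{pmatrix}.
$$
Then $H$ is the sum of $H_0=b_0\otimes1+\sum_ib_i\otimes y_i$ and $\sum_ib_i\otimes s_i$. These two elements are free over $M_{2k}(\CC)$, and the second is semicircular with covariance $\eta(Z)=\sum_ib_iZb_i$. For $\ee>0$ we consider:
\begin{itemize}
\item the Cauchy transform $G=\EE[(i\ee-H)^{-1}]$;
\item the subordination function $\omega=i\ee-\eta(G)$, and $R=(\omega-H_0)^{-1}$;
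\item the positive definite matrices $V=-\Im G$ and $\Omega=\Im\omega=\ee+\eta(V)$;
\item the potential $u_\ee=\frac12\log\Delta(i\ee-H)=\frac12\varphi(\log(L^*L+\ee^2))$, which decreases to $\log\Delta(L)$ as $\ee\downarrow0$.
\end{itemize}
The subordination relation \cite{V95,BMS} states that
\begin{equation}\label{sub}
G=\EE[R].
\end{equation}
Since $R^*-R=2iR\Omega R^*=2iR^*\Omega R$, it gives
\begin{equation}\label{ward}
V=\EE[R\Omega R^*]=\EE[R^*\Omega R].
\end{equation}
The matrix $V=\ee\,\EE[(H^2+\ee^2)^{-1}]$ is block diagonal, say $V=V_1\oplus V_2$, and hence so is $\Omega$. As $LL^*$ and $L^*L$ have the same distribution with respect to $\varphi$,
\begin{equation}\label{balance}
\Tr V_1=\Tr V_2.
\end{equation}
We also need a formula which is well known in special cases (see \cite{MS,Zh}):
\begin{equation}\label{det}
2u_\ee=\log\Delta(\omega-H_0)+\tfrac12\Re\Tr(G\eta(G)).
\end{equation}
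To check it, differentiate in $\ee$. The left side gives $\Re\Tr(iG)$. By \eqref{sub}, the right side gives $\Re\Tr(G(i-\eta(G')))+\Re\Tr(G\eta(G'))$, which is the same. Both sides are $2k\log\ee+o(1)$ as $\ee\to\infty$.

\subsection{From the subordination function to the density}

\begin{theorem}\label{main}
Let $P\in\cF$ be nonconstant, let $t>0$, and let $\mu$ be the Brown measure of $P(y_1+ts_1,\dots,y_n+ts_n)$.
\begin{enumerate}
\item If $P$ is not exceptional, then $\mu$ is absolutely continuous. Its density is locally bounded outside a finite set which depends only on $P$.
\item If $P$ is exceptional, then there is a representation $P=q(Y)$, with $Y$ pseudo-Hermitian and independent of $y$ and $t$, such that
$$
\mu=h_2(z)\,d^2z+q_*\bigl(h_1(r)\,dr\bigr).
$$
Here $h_1\in L^1(\RR)$ is locally bounded outside a finite set, and $h_2\in L^1(\CC)$ is locally bounded outside the union of $q(\RR)$ and a finite set.
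\item For every exceptional $P$ there are $y$ and $t>0$ for which $\mu$ is not absolutely continuous.
\end{enumerate}
\end{theorem}

\begin{proof}
The argument is divided into four lemmas. The first two concern the transforms of Section \ref{transforms}. In them, $a$ ranges over a compact set $\cK$ of irreducible pencils and $0<\ee\le1$. The letter $C$, and the word ``bounded'', refer to constants that depend only on $\cK$ and $\max_i\|y_i\|$.

\begin{lemma}\label{apriori}
With $v=\|V\|$ we have
$$
C^{-1}v\le V\le Cv,\qquad C^{-1}v\le\Omega\le Cv,\qquad v+\|G\|+\|R^{-1}\|\le C.
$$
\end{lemma}

\begin{proof}
Set $c_j=\Omega^{-1/2}b_jV^{1/2}$ and $Q=V^{-1/2}R\Omega^{1/2}$. The inequality $\eta(V)\le\Omega$ says that $\sum_ic_ic_i^*\le1$, and \eqref{ward} says that $\EE[QQ^*]=1$. In particular $\|c_i\|\le1$ for $i\ge1$, $\|\EE[Q]\|\le1$ and $\|Q\|_2=\sqrt{2k}$.

We first bound $c_0$. Let $c=\Omega^{-1/2}(i\ee-b_0)V^{1/2}$. By \eqref{sub},
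$$
Q^{-1}=c-K,\qquad K=\sum_ic_i\EE[Q]c_i+\sum_ic_i\otimes y_i,
$$
and $K$ is bounded. From $\EE[QQ^*]=1$ we obtain
$$
\|c\|_2=\|cQ\|_2=\|1+KQ\|_2\le C.
$$
Since $V$ and $\Omega$ are block diagonal, $-c_0$ is the off-diagonal part of $c$. So $c_0$ is bounded.

Next we bound $c_0^{-1}$. The matrix $Gb_i$ is similar to the contraction $\EE[Q]c_i$, so $\Tr(G\eta(G))=\sum_i\Tr((Gb_i)^2)$ is bounded. As $\|i\ee-H\|\le C$, formula \eqref{det} gives $\Delta(R)\ge C^{-1}$. On the other hand,
$$
2\log\Delta(Q)=\varphi(\log QQ^*)\le\varphi(QQ^*-1)=0.
$$
Therefore
$$
|\det c_0|=|\det a_0|^2\Bigl(\frac{\det V}{\det\Omega}\Bigr)^{1/2}
=|\det a_0|^2\,\frac{\Delta(R)}{\Delta(Q)}\ge C^{-1},
$$
and $c_0^{-1}$ is bounded.

It follows that the matrices
$$
c_0^{-1}c_i=V_1^{-1/2}(a_ia_0^{-1})^*V_1^{1/2}\ \oplus\ V_2^{-1/2}a_0^{-1}a_iV_2^{1/2}
$$
are bounded. Each of the tuples $((a_ia_0^{-1})^*)_i$ and $(a_0^{-1}a_i)_i$ generates $M_k(\CC)$, so its words of length at most $k^2$ span $M_k(\CC)$. By compactness of $\cK$, every contraction is a combination of these words with bounded coefficients. Hence $\|V_l^{-1/2}ZV_l^{1/2}\|\le C\|Z\|$ for all $Z\in M_k(\CC)$ and $l=1,2$. Choose $Z$ of rank one, mapping a top eigenvector of $V_l$ to a bottom one. This shows that $V_l$ has bounded condition number, and \eqref{balance} then gives the estimate for $V$.

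The estimate for $\Omega$ follows from $\Omega^{-1/2}=c_0V^{-1/2}b_0^{-1}$. Finally $G=V^{1/2}\EE[Q]\Omega^{-1/2}$ is bounded, and so are $v\le\|G\|$ and $R^{-1}=i\ee-\eta(G)-H_0$.
\end{proof}

\begin{lemma}\label{deriv}
Let $e\in M_k(\CC)$ with $\|e\|\le1$. Replace $a_0$ by $a_0+re$, $r\in\RR$, and let $\partial$ denote differentiation at $r=0$. Then $|\partial u_\ee|\le C$. If no pencil in $\cK$ is self-dual, then also $|\partial^2u_\ee|\le C$.
\end{lemma}

\begin{proof}
Let $B=\left(\begin{smallmatrix}0&e\\e^*&0\end{smallmatrix}\right)$ and $Z=\partial G$. Then
$$
\partial u_\ee=-\tfrac12\Re\Tr(GB),\qquad \partial^2u_\ee=-\tfrac12\Re\Tr(ZB),
$$
so the first claim follows from Lemma \ref{apriori}.

Differentiating \eqref{sub} gives $Z=\EE[R(B+\eta(Z))R]$. In terms of the matrices $T=ZV^{-1}$ and $S=(B+\eta(Z))\Omega^{-1}$, we have
\begin{equation}\label{ST}
S\Omega=B+\eta(TV),\qquad TV=\EE[RS\Omega R].
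\end{equation}
We shall see that $S$ and $T$ nearly intertwine the $b_j$. Define
$$
D_j=Sb_j-b_jT\quad(0\le j\le n),\qquad D=RS-TR^*,
$$
and put $\alpha=\Tr(S^*VS\Omega)$, $\beta=\Tr(T^*\Omega TV)$. Using $\eta(V)=\Omega-\ee$ and the first equation in \eqref{ST}, we find
\begin{align*}
\sum_i\Tr\bigl((Sb_i)^*V(Sb_i)V\bigr)&=\alpha-\ee\Tr(S^*VS),\\
\sum_i\Tr\bigl((b_iT)^*V(b_iT)V\bigr)&=\beta-\ee\Tr(T^*TV),\\
\sum_i\Tr\bigl((Sb_i)^*V(b_iT)V\bigr)&=\alpha-\Tr(S^*VB).
\end{align*}
Using \eqref{ward} and the second equation in \eqref{ST}, we find
$$
\varphi\bigl((RS)^*\Omega RS\Omega\bigr)=\alpha,\qquad
\varphi\bigl((TR^*)^*\Omega TR^*\Omega\bigr)=\varphi\bigl((TR^*)^*\Omega RS\Omega\bigr)=\beta.
$$
Thus $\varphi(D^*\Omega D\Omega)=\alpha-\beta$. When we add this to the expansion of $\sum_i\Tr(D_i^*VD_iV)$, the terms $\alpha$ and $\beta$ cancel:
\begin{multline}\label{squares}
\sum_i\Tr(D_i^*VD_iV)+\varphi(D^*\Omega D\Omega)+\ee\Tr(S^*VS)+\ee\Tr(T^*TV)\\
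=2\Re\Tr(S^*VB).
\end{multline}
Let $\delta\ge0$ be given by
$$
\delta^2=\sum_i\|D_i\|_2^2+\|D\|_2^2+\ee^2\|S\|_2^2+\ee^2\|T\|_2^2.
$$
By Lemma \ref{apriori}, and since $\ee v\le C$, the identity \eqref{squares} implies
\begin{equation}\label{energy}
v^2\delta^2\le C\,|\Tr(S^*VB)|.
\end{equation}

The matrix $D_0$ does not occur in $\delta$, but it is controlled by it. Indeed,
$$
R^{-1}D(R^*)^{-1}=S(R^*)^{-1}-R^{-1}T
=-i\ee(S+T)-D_0-\sum_iD_i\otimes y_i+\eta(G)T-S\eta(G^*),
$$
and since $\EE[D]=GS-TG^*$,
$$
\eta(G)T-S\eta(G^*)=\sum_i\bigl(b_i\EE[D]b_i-b_iGD_i-D_iG^*b_i\bigr).
$$
As $G$ and $R^{-1}$ are bounded, we conclude that $\|D_0\|_2\le C\delta$.

Now split $S$ and $T$ into $k\times k$ blocks. The diagonal blocks of $D_j$ are
$$
S_{12}a_j^*-a_jT_{21}\qquad\text{and}\qquad S_{21}a_j-a_j^*T_{12}.
$$
Suppose that $Ua_j=a_j^*W$ for $0\le j\le n$. Then $U=a_0^*Wa_0^{-1}$, and $W$ intertwines the irreducible tuples $(a_0^{-1}a_i)_i$ and $((a_0^*)^{-1}a_i^*)_i$. By Schur's lemma $W$ is zero or invertible, and the second possibility would make $a$ self-dual. So the linear map $(U,W)\mapsto(Ua_j-a_j^*W)_j$ is injective. The same holds with $a_j$ and $a_j^*$ interchanged. By compactness both maps are bounded below, uniformly on $\cK$. Hence the off-diagonal blocks of $S$ and $T$ have norm at most $C\delta$.

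The diagonal blocks of $VB$ vanish. So only the off-diagonal blocks of $S$ and $T$ contribute to $\Tr(S^*VB)$ and to $\Tr(ZB)=\Tr(TVB)$, and both traces are at most $Cv\delta$ in modulus. By \eqref{energy}, $v\delta\le C$. Therefore $|\Tr(ZB)|\le C$.
\end{proof}

We turn to the choice of the pencil. Let $Y\in\cF$ have degree $d\ge1$ and constant term $Y(0)=0$. The following construction is a minimal realization. The link between its irreducibility and factorization is known \cite{HKV}, and we prove the form that we need.

\begin{lemma}\label{lin}
There are $k\ge1$ and $a_1,\dots,a_n\in M_k(\CC)$ with the following properties, where $a_0(z)=\diag(z,1,\dots,1)$ and $L_z=a_0(z)+\sum_ia_ix_i$.
\begin{enumerate}
\item $\Delta(L_z(X))=\Delta(z-Y(X))$ for every tuple $X$ in $\cM$, and $\det L_z(\Xi)=\det(z-Y(\Xi))$ for every matrix tuple $\Xi$.
\item If $z\ne0$ and $z-Y$ is not a product of two nonconstant polynomials, then the pencil $(a_0(z),a_1,\dots,a_n)$ is irreducible.
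\end{enumerate}
\end{lemma}

\begin{proof}
Define linear maps $\rho_i$ on $\cF$ by $g=g(0)+\sum_i(\rho_ig)x_i$. Let $\cV$ be the span of all $\rho_{i_1}\cdots\rho_{i_l}Y$ with $l\ge1$. Its elements have degree less than $d$, and $1\in\cV$. Choose a basis $g_1=1,g_2,\dots,g_k$ adapted to the filtration by degree, with $g_j(0)=0$ for $j\ge2$. Let $a_i$ be the matrix of the map
$$
g_1\mapsto-\rho_iY,\qquad g_j\mapsto-\rho_ig_j\quad(j\ge2).
$$
Then $(g_1,\dots,g_k)L_z=(z-Y,0,\dots,0)$. The lower right corner of $L_z$ of size $k-1$ is unitriangular, because the $\rho_i$ lower the degree. Multiply $L_z$ on the left by the unitriangular matrix obtained from the identity by replacing its first row with $(g_1,\dots,g_k)$. The result is block triangular, and its diagonal blocks are $z-Y$ and that corner. This proves (1).

For (2), put $f=z-Y$. The matrix $-a_ia_0(z)^{-1}$ represents the restriction to $\cV$ of the map
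$$
A_ig=\rho_i\bigl(g-z^{-1}g(0)f\bigr),\qquad g\in\cF.
$$
By Burnside's theorem it suffices to show that a nonzero subspace $\cW\subset\cV$ which is invariant under all $A_i$ equals $\cV$. Let $I=\cW\cF+f\cF$, and let $\mathfrak m$ be the ideal of polynomials without constant term. The identity
$$
g-z^{-1}g(0)f=\sum_i(A_ig)x_i
$$
shows that $I/I\mathfrak m$ is spanned by $f$. By (A1), $I$ is therefore free of rank one, say $I=g_0\cF$. As $g_0$ is a left factor of $f$, either $I=f\cF$ or $I=\cF$. The first case is impossible, because the elements of $\cW$ have degree less than $d$. So $I=\cF$.

For $g,p\in\cF$ we have $A_i(gp)=g\rho_ip+p(0)A_ig$, and $A_if=0$. Hence a product of more than $\deg p$ of the maps $A_i$ sends $\cW p+\CC fp$ into $\cW$. Since $\cV\subset I$, all sufficiently long products send $\cV$ into $\cW$. But $\rho_iY=zA_i1$ and $\rho_ig=A_ig-g(0)A_i1$ for $g\in\cV$, so that $\cV=\sum_iA_i\cV$. Thus $\cV=\cW$.
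\end{proof}

Let $\Sigma$ be the set of $z\ne0$ for which the pencil of Lemma \ref{lin} is self-dual.

\begin{lemma}\label{line}
The set $\Sigma$ lies on a line $e^{i\theta}\RR$. If $\Sigma$ is infinite, then $e^{-i\theta}Y$ is pseudo-Hermitian.
\end{lemma}

\begin{proof}
Let $z\in\Sigma$, and let $\Xi$ be a Hermitian tuple of size $N$. Taking determinants in $(U\otimes1)L_z(\Xi)=L_z(\Xi)^*(W\otimes1)$ gives
$$
(\det U)^N\det(z-Y(\Xi))=(\det W)^N\,\overline{\det(z-Y(\Xi))}.
$$
Dividing by the same identity for $\Xi=0$, we see that
\begin{equation}\label{real}
\det\bigl(1-z^{-1}Y(\Xi)\bigr)\in\RR.
\end{equation}
Replace $\Xi$ by $r\Xi$, $r\in\RR$, and take the coefficient of $r^{dN}$. This shows that $z^{-N}\det Y_d(\Xi)$ is real, where $Y_d$ is the homogeneous part of $Y$ of degree $d$. By (A4), for each large $N$ we can choose $\Xi$ with $\det Y_d(\Xi)\ne0$. So if $z,z'\in\Sigma$, then $(z/z')^N$ is real for all large $N$, and $z/z'$ is real.

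Suppose that $\Sigma$ is infinite, and put $\tilde Y=e^{-i\theta}Y$. By \eqref{real}, $\det(1-w\tilde Y(\Xi))$ is real for infinitely many real $w$, so it has real coefficients. Hence $\tilde Y(\Xi)$ and $\tilde Y^*(\Xi)$ have the same characteristic polynomial for Hermitian $\Xi$, and by Zariski density for all $\Xi$. By (A3), $J\tilde Y=\tilde Y^*J$ for some $J\neq0$. The same equation holds for $J^*$, and one of $J+J^*$ and $i(J-J^*)$ is nonzero.
\end{proof}

We can now prove the theorem. Write $P=q(Y)$ with $Y$ of minimal degree and $Y(0)=0$. Then $Y$ is not composite. By (A2) and Lemma \ref{lin}, the pencil of $Y$ is irreducible for $z$ outside a finite set $F$. Neither $F$ nor $\Sigma$ depends on $y$ or $t$. Put $X=y+ts$ and $\nu=\mu_{Y(X)}$, so that $\mu=q_*\nu$.

The measure $\nu$ has no atoms. Indeed, $X$ has finite free Fisher information \cite{V98}. By \cite[Theorem 1.1]{BM}, every nonconstant selfadjoint polynomial in such a tuple has a H\"older continuous distribution function. Applying this to $(z-Y)^*(z-Y)$, we see that $u(z)=\log\Delta(z-Y(X))$ is finite for every $z$. At an atom it would be $-\infty$.

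Apply Section \ref{transforms} to the pencil $(a_0(z),ta_1,\dots,ta_n)$ and the tuple $y/t$. The factor $t$ affects neither irreducibility nor self-duality. The smooth functions $u_\ee(z)$ decrease to $u(z)$, hence converge to it in $L^1_{\rm loc}$. By Lemma \ref{deriv} their gradients are uniformly bounded on compact subsets of $\CC\setminus F$, and their Laplacians are uniformly bounded on compact subsets of $\CC\setminus(F\cup\Sigma)$. So $\nu$ has a locally bounded density outside the closure of $F\cup\Sigma$, and $\nabla u$ is locally bounded outside $F$.

If $\Sigma$ is finite, then $\nu$ is absolutely continuous, because it has no atoms. So is $q_*\nu$, and its density is locally bounded outside $q(F\cup\Sigma)$ and the critical values of $q$. By Lemma \ref{line} this case occurs whenever $P$ is not exceptional. This proves (1).

If $\Sigma$ is infinite, we rotate $Y$, adjusting $q$, $F$ and $\nu$ accordingly, so that $Y$ is pseudo-Hermitian and the line is $\RR$. Then $\nu$ is absolutely continuous off $\RR$. Let $\chi$ be a smooth cutoff which equals $1$ on a disc of radius $r$, vanishes outside the concentric disc of radius $2r$, and satisfies $|\nabla\chi|\le2/r$. For small $r$, locally uniformly away from $F$,
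$$
\int\chi\,d\nu=-\frac1{2\pi}\int\nabla\chi\cdot\nabla u\,d^2z=O(r).
$$
So the restriction of $\nu$ to $\RR$ has a density which is locally bounded outside $F$. This gives the conclusion of (2). To finish the proof of (2), we must know that $\Sigma$ is infinite for every exceptional $P$. That follows from (3), since a finite $\Sigma$ gives absolute continuity for all $y$ and $t$.

It remains to prove (3). Now let $P=q(Y)$ be any representation with $JY=Y^*J$ and $J=J^*\ne0$. By (A4) there is a Hermitian tuple $\Xi$ of odd size $N$ such that $J(\Xi)$ is invertible and $Y(\Xi)$ has distinct eigenvalues. The matrix $Y(\Xi)$ is similar to its adjoint, so it has a real eigenvalue $\lambda$, with eigenvector $\xi$ say. The vector $J(\Xi)\xi$ is an eigenvector of $Y(\Xi)^*$ for $\lambda$. As $\lambda$ is simple, $\langle J(\Xi)\xi,\xi\rangle\neq0$. Changing the sign of $J$ if necessary, we may assume that this number is positive.

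Take $y=\Xi$ in the tracial free product of $M_N(\CC)$ and $W^*(s)$, and let $X=y+ts$ act on the standard Hilbert space. Fix a disc $\mathcal D$ around $\lambda$ whose closure contains no other eigenvalue of $Y(\Xi)$. For small $t$ the Riesz idempotent $\Pi_t$ of $Y(X)$ for $\mathcal D$ is defined, and it depends norm continuously on $t$. We have $\Pi_0^*J(y)\Pi_0\ge\gamma\Pi_0^*\Pi_0$ for some $\gamma>0$. So for small $t$ the form $\langle J(X)\cdot,\cdot\rangle$ is an inner product on the range of $\Pi_t$, equivalent to the given one. The operator $Y(X)$ is selfadjoint for this inner product, so its spectrum in $\mathcal D$ is real. Moreover,
$$
\mu_{Y(X)}(\mathcal D)=\frac1{2\pi i}\oint_{\partial\mathcal D}\tau\bigl((z-Y(X))^{-1}\bigr)\,dz=\tau(\Pi_t)=\frac1N,
$$
because the trace is constant along a continuous path of idempotents. Thus $\mu$ gives mass at least $1/N$ to $q(\RR)$, which has zero area.
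\end{proof}

When $y=0$ the subordination equation is algebraic, and a routine argument gives further smoothness.

\begin{prop}\label{analytic}
If $y=0$, then the density of the absolutely continuous part of $\mu$ is real analytic outside a semialgebraic set of dimension at most one.
\end{prop}

\begin{proof}
Equation \eqref{sub} becomes $G(i\ee-b_0(z)-\eta(G))=1$, and this equation has exactly one solution with $\Im G<0$ \cite{HRS}. So $G$ is a semialgebraic function of $(z,\ee)$. For $z\notin F$ it is bounded as $\ee\downarrow0$. It therefore has a limit, which is semialgebraic in $z$, and hence real analytic outside a semialgebraic set of dimension at most one \cite{BCR}. The components of $\nabla u_\ee$ are fixed real linear functions of $G$. By dominated convergence, $\nabla u$ is given by the same functions of the limit. This proves the claim for $\nu$, and it is preserved under $q_*$.
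\end{proof}

\section{Applications}

\subsection{Polynomials in circular elements}

It is usually easy to see that a polynomial is not exceptional. We give two tests. For the second, let $n=2m$ and use the free generators $\zeta_j=x_{2j-1}+ix_{2j}$ and $\zeta_j^*$ of $\cF$. Let $\deg_\zeta g$ be the largest number of unstarred letters in a monomial of $g$, and define $\deg_{\zeta^*}g$ in the same way with starred letters.

\begin{corollary}\label{tests}
The conclusion of Theorem \ref{main}(1) holds if either
\begin{enumerate}
\item the set of scalar values $P(\RR^n)\subset\CC$ has nonempty interior, or
\item $\deg_\zeta P\ne\deg_{\zeta^*}P$.
\end{enumerate}
In particular, let $c_1,\dots,c_m$ be $*$-free circular elements, and let $w_1,\dots,w_m\in\cM$ be any family which is $*$-free from them. Then $p(w_1+c_1,\dots,w_m+c_m)$ has an absolutely continuous Brown measure for every nonconstant non-commutative polynomial $p$.
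\end{corollary}

\begin{proof}
Suppose that $P=q(Y)$ and $JY=Y^*J$ with $J\ne0$. For large $N$, the Hermitian tuples with $J(\Xi)$ invertible are dense. So $Y(\Xi)$ has a real characteristic polynomial for every Hermitian $\Xi$ of that size. Taking scalar matrices gives $Y(\RR^n)\subset\RR$. Hence $P(\RR^n)\subset q(\RR)$, and (1) fails.

Both degrees are additive on products, so $\deg_\zeta Y=\deg_\zeta Y^*=\deg_{\zeta^*}Y$. Composition with $q$ multiplies each of them by $\deg q$, and (2) fails as well.

For the last statement, take $P=p(\zeta_1,\dots,\zeta_m)$ and $t=2^{-1/2}$, and let $y$ consist of the real and imaginary parts of the $w_j$.
\end{proof}

The first test covers the example \eqref{example}. The second covers the commutator $c_1c_2-c_2c_1$, and it recovers the absolute continuity for $c^2+c^*$ from \cite{CKMYZ}. The finite set in Theorem \ref{main}(1) cannot be omitted: the Brown measure of $c^2$ has density $(2\pi|z|)^{-1}$ on the unit disc.

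\subsection{The product of two selfadjoint elements}

The polynomial $Y=x_1x_2$ is pseudo-Hermitian, with $J=x_2$. It is not composite, so the curve in Theorem \ref{main}(2) is a line, and by the proof of (3) this line is $\RR$. Take
$$
y_1=\begin{pmatrix}1&0&0\\0&-1&0\\0&0&1\end{pmatrix},\qquad
y_2=\begin{pmatrix}0&1&0\\1&0&0\\0&0&1\end{pmatrix}.
$$
Then $y_1y_2$ has eigenvalues $1$, $i$ and $-i$. For small $t>0$, the Brown measure of $(y_1+ts_1)(y_2+ts_2)$ gives mass $1/3$ to a neighbourhood of each of them. By Theorem \ref{main} and the proof of its third part, the mass near $1$ has a density on the real line, while the remaining mass $2/3$ has a density in the plane. So both terms in Theorem \ref{main}(2) can be present at once. Such coexistence has been described in the physics literature on pseudo-Hermitian random matrices \cite{FR}.

The singular part depends on $y$. For $y=0$ the same product is $R$-diagonal, so its Brown measure is rotation invariant \cite{HL}. It therefore gives no mass to $\RR$, and it is absolutely continuous.

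\begin{thebibliography}{99}

\bibitem{AEK} O. Ajanki, L. Erd\H{o}s, T. Kr\"uger, \emph{Stability of the matrix Dyson equation and random matrices with correlations}, Probab. Theory Related Fields 173 (2019), 293--373.

\bibitem{AK1} J. Alt, T. Kr\"uger, \emph{Inhomogeneous circular law for correlated matrices}, J. Funct. Anal. 281 (2021), 109120.

\bibitem{AK2} J. Alt, T. Kr\"uger, \emph{Brown measures of deformed $L^\infty$-valued circular elements}, preprint, 2024.

\bibitem{BM} M. Banna, T. Mai, \emph{H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information}, J. Funct. Anal. 279 (2020), 108710.

\bibitem{BMS} S. Belinschi, T. Mai, R. Speicher, \emph{Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem}, J. Reine Angew. Math. 732 (2017), 21--53.

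\bibitem{BSS} S. Belinschi, P. \'Sniady, R. Speicher, \emph{Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method}, Linear Algebra Appl. 537 (2018), 48--83.

\bibitem{BSTV} S. Belinschi, R. Speicher, J. Treilhard, C. Vargas, \emph{Operator-valued free multiplicative convolution: analytic subordination theory and applications to random matrix theory}, arXiv:1209.3508.

\bibitem{BYZ} S. Belinschi, Z. Yin, P. Zhong, \emph{The Brown measure of a sum of two free random variables, one of which is triangular elliptic}, Adv. Math. 441 (2024), 109562.

\bibitem{BL} P. Biane, F. Lehner, \emph{Computation of some examples of Brown's spectral measure in free probability}, Colloq. Math. 90 (2001), 181--211.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Br} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in: Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986, 1--35.

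\bibitem{Co} P. M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge University Press, 2006.

\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, \emph{Brown measures and spectral convergence for arbitrary GUE polynomials}, arXiv:2611.12785.

\bibitem{CGH} N. Cook, A. Guionnet, J. Husson, \emph{Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022), 2284--2320.

\bibitem{EH} D. Evans, R. H{\o}egh-Krohn, \emph{Spectral properties of positive maps on $C^*$-algebras}, J. London Math. Soc. (2) 17 (1978), 345--355.

\bibitem{FR} J. Feinberg, R. Riser, \emph{Pseudo-hermitian random matrix theory: a review}, J. Phys. Conf. Ser. 2038 (2021), 012009.

\bibitem{Gu} L. Gurvits, \emph{Classical complexity and quantum entanglement}, J. Comput. System Sci. 69 (2004), 448--484.

\bibitem{HL} U. Haagerup, F. Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras}, J. Funct. Anal. 176 (2000), 331--367.

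\bibitem{Han} Y. Han, \emph{Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints}, arXiv:2611.20657.

\bibitem{HKV} J. W. Helton, I. Klep, J. Vol\v{c}i\v{c}, \emph{Geometry of free loci and factorization of noncommutative polynomials}, Adv. Math. 331 (2018), 589--626.

\bibitem{HRS} J. W. Helton, R. Rashidi Far, R. Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007), rnm086.

\bibitem{MS} T. Mai, R. Speicher, \emph{Fuglede--Kadison determinants of matrix-valued semicircular elements}, preprint, 2024.

\bibitem{Ro} L. H. Rowen, \emph{Polynomial Identities in Ring Theory}, Academic Press, 1980.

\bibitem{SS} D. Shlyakhtenko, P. Skoufranis, \emph{Freely independent random variables with non-atomic distributions}, Trans. Amer. Math. Soc. 367 (2015), 6267--6291.

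\bibitem{V95} D. Voiculescu, \emph{Operations on certain non-commutative operator-valued random variables}, Ast\'erisque 232 (1995), 243--275.

\bibitem{V98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}, Invent. Math. 132 (1998), 189--227.

\bibitem{Vol} J. Vol\v{c}i\v{c}, \emph{Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. 148 (2020), 3661--3671.

\bibitem{Zh} P. Zhong, \emph{Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra}, arXiv:2108.09844.

\end{thebibliography}

\end{document}
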